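\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\newcommand{\PP}{\mathbb P}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\CO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\mumin}{\mu_{\min}}

\title[Algebraic Points and Euler Characteristics]
{Algebraic Points and Euler Characteristics on Complements of Very General Hypersurfaces}
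\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D\subset\PP^n$ be a very general hypersurface of degree $d$. Xi Chen proved that $2g(C)-2+|f^{-1}(D)|\ge (d-2n)\deg f$ for every curve $f:C\to\PP^n$ not contained in $D$. We show that this is the case $m=1$ of a sharp inequality for irreducible $m$-valued maps, with coefficient $d-2n-2m+2$, in which the genus and the intersections with $D$ are counted on the base curve. We also extend Chen's inequality to Euler characteristics of subvarieties of every dimension, and we answer a question of Geng Xu by showing that every curve meets $D$ in at least $d-2n+2$ points.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{Chen's inequality and algebraic points}

Let $D\subset\PP^n$, $n\ge2$, be a very general hypersurface of degree $d$, and put $U=\PP^n\setminus D$. The logarithmic Kobayashi conjecture predicts that $U$ is hyperbolic once $d\ge 2n+1$. Its algebraic counterpart is the main theorem of \cite{C}.

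\begin{thm}[X. Chen]\label{chen}
Let $f:C\to\PP^n$ be a nonconstant morphism from a smooth irreducible projective curve, with $f(C)\not\subset D$. Then
\begin{equation}\label{eq:chen}
2g(C)-2+|f^{-1}(D)|\ge (d-2n)\deg f,
\end{equation}
where $\deg f=\deg f^*\CO(1)$.
\end{thm}

Chen states this for $f$ birational onto its image, and the Riemann--Hurwitz formula gives the rest. His proof is by degeneration. Pacienza and Rousseau \cite{PR} found a variational proof, which also shows that all subvarieties of $U$ are of log general type for $d\ge 2n+1$. Chen, Riedl and Yeong \cite{CRY} obtained a positive coefficient for $d=2n$ outside a proper closed subset, and Abe \cite{A} studied divisors moving over a curve. Recently Guo, Hou and Xie proved that $U$ is hyperbolic for almost every $D$ of degree $d\ge2n+1$ \cite{GHX1}. For $n=2$ they obtained the coefficient $d-3-\varepsilon$ for all but finitely many curves of genus at most one \cite{GHX2}.

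In Diophantine language, \eqref{eq:chen} is an optimal height bound for the integral points of $U$ that are rational over a given function field $\BC(\Gamma)$. An algebraic point of degree $m$ over $\BC(\Gamma)$ is a pair of morphisms
\[
\Gamma\xleftarrow{\ \pi\ }C\xrightarrow{\ f\ }\PP^n,\qquad \deg\pi=m,
\]
where $C$ and $\Gamma$ are smooth irreducible projective curves and $(\pi,f)$ is birational onto its image. The point is integral outside $\Sigma=\pi(f^{-1}(D))$. It defines a map $\Gamma\to\Sym^m\PP^n$ which has degree $\deg f$ in the Chow embedding and sends $\Gamma\setminus\Sigma$ into $\Sym^mU$.

\begin{question}\label{q}
What is the optimal height bound for integral points of degree $m$?
\end{question}

There is a familiar way to get some bound, which goes back to Vojta's treatment of Wirsing's theorem. One combines \eqref{eq:chen} with $|f^{-1}(D)|\le m|\Sigma|$ and the Castelnuovo--Severi inequality $2g(C)-2\le m(2g(\Gamma)-2)+(2m-2)\deg f$. The result is
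\begin{equation}\label{eq:weak}
2g(\Gamma)-2+|\Sigma|\ge \frac{d-2n-2m+2}{m}\,\deg f.
\end{equation}
See \cite{L} for inequalities of Wirsing type and \cite{CCR,GP} for the hyperbolicity of symmetric powers. Our main result removes the denominator.

\begin{thm}\label{main}
Let $(\pi,f)$ be an algebraic point of degree $m\ge1$ over $\BC(\Gamma)$, with $f$ nonconstant and $f(C)\not\subset D$. Then
\begin{equation}\label{eq:main}
2g(\Gamma)-2+|\pi(f^{-1}(D))|\ \ge\ (d-2n-2m+2)\deg f.
\end{equation}
If equality holds, then $f(C)$ is a line.
\end{thm}

For $m=1$ this is Theorem \ref{chen}, with a description of the extremal curves. It answers Question \ref{q}, in view of the next remark.

\begin{rem}\label{sharp}
Equality is attained in \eqref{eq:main} for all $n$, $m$ and $d\ge 2n+2m-2$.

First, for $d\ge2n-1$ there is a line $\ell$ having contact of order at least $2n-1$ with $D$. Indeed, this imposes $2n-1$ equations on the $(2n-1)$-dimensional variety of pointed lines. For the affine equation $x_1^{2n-1}+\sum_{i=2}^n x_ix_1^{2i-4}$, the $x_1$-axis pointed at the origin is a transversal solution, so a solution exists for general $D$. A general $D$ of this degree contains no line. Hence $|\ell\cap D|\le d-2n+2$, and equality holds by \eqref{eq:chen}.

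Now take $C=\ell$, and let $\pi:\ell\to\PP^1$ be a function of degree $m$ whose zeros and poles are $2m$ distinct points of $\ell\cap D$. Then $|\Sigma|\le d-2n-2m+4$, which forces equality in \eqref{eq:main}.
\end{rem}

By Riemann--Hurwitz, Theorem \ref{main} also improves \eqref{eq:chen} itself for curves that cover other curves.

\begin{cor}
In Theorem \ref{chen}, assume that $f$ is birational onto its image and that $C\setminus f^{-1}(D)$ has a finite morphism of degree $m$ onto a smooth curve. This is so, for example, if it has a group of automorphisms of order $m$. Then
\[
2g(C)-2+|f^{-1}(D)|\ge m(d-2n-2m+2)\deg f.
\]
\end{cor}

The coefficient exceeds $d-2n$ by $(m-1)(d-2n-2m)$.

\subsection{Higher dimensions and Xu's question}

The left side of \eqref{eq:chen} is minus an Euler characteristic. Read in this way, the inequality holds in every dimension. We write $\chi_{IH}$ for the Euler characteristic of intersection cohomology. It is the usual Euler characteristic for a smooth variety, and that of the normalization for a curve.

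\begin{thm}\label{euler}
Let $d\ge 2n$.
\begin{enumerate}
\item Every perverse sheaf $\cP$ on $U$ satisfies $\chi(U,\cP)\ge0$.
\item Every irreducible subvariety $Z\subset\PP^n$ of dimension $k\ge1$ with $Z\not\subset D$ satisfies
\[
(-1)^k\chi_{IH}(Z\setminus D)\ \ge\ (d-2n+k-1)\,d^{k-1}\deg Z.
\]
\end{enumerate}
\end{thm}

The case $k=1$ is Chen's inequality. General linear subspaces show that the leading term $d^k\deg Z$ is correct for every $k$. Part (1) fails for $d=2n-1$, because $U$ then contains a closed copy of $\mathbb A^1$ by Remark \ref{sharp}. Positivity as in (1) is known for semiabelian varieties \cite{FK} and for projective manifolds with nef cotangent bundle \cite{LMW}. Here $\pi_1(U)$ is finite, and $\Omega_{\PP^n}(\log D)$ is not nef, since it has the quotient $\CO(-1)$ along a polar hypersurface of $D$.

One of the motivations of \cite{C} was a question of G. Xu. He proved in \cite{X} that $|C\cap D|\ge d-2$ for $n=2$, whatever the genus of $C$, and asked for the analogue in higher dimensions. Chen records the expected bound $d-2n+2$ and notes that \eqref{eq:chen} does not give it.

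\begin{thm}\label{xu}
Every irreducible curve $C\subset\PP^n$ meets $D$ in at least $d-2n+2$ distinct points.
\end{thm}

This is sharp for $d\ge 2n-1$, again by Remark \ref{sharp}.

\subsection{Basic strategy}

All three proofs start from the variational method of Clemens \cite{Cl}, Ein \cite{E} and Voisin \cite{V}, in the logarithmic form of \cite{PR}. We express it through derivations of the ground field, as is usual in Diophantine geometry over function fields.

For Theorem \ref{main} we regard the $m$ conjugates of $f$ as a curve in $(\PP^n)^m$. It has $mn-1$ normal directions, and the standard estimate loses $\deg f$ in each of them. We must reduce this loss from the order of $mn$ to the order of $m+n$. The Harder--Narasimhan filtration of $f^*\Omega_{\PP^n}(1)$ attaches a flag of moving linear spaces to each conjugate; these are versions of the scrolls of Coskun and Riedl \cite{CR}. By Galois symmetry the flags divide the conjugates into blocks. A large loss in one direction requires large blocks in small linear spaces, and such blocks leave few directions in which the curve can move. Lemma \ref{balance} makes this balance precise. The remaining issue is the ramification of $\pi$, part of which we recover in Lemma \ref{separate}.

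Theorems \ref{euler} and \ref{xu} rest on the global generation lemma of \cite{PR}. For the first we apply it to conormal varieties and use the index theorem of Wu and Zhou \cite{WZ}. For the second we combine it with the residue theorem. The idea of separating points by forms on the universal family comes from the study of zero-cycles on generic hypersurfaces by Voisin and Fakhruddin; see \cite{Fa}, and also \cite{HKM}.

\subsection{Some questions}

Our proof of Theorem \ref{main} uses the irreducibility of $C$, and we do not know whether it is needed.

\begin{question}
Does \eqref{eq:main} hold for reduced but reducible curves in $\Gamma\times\PP^n$? Do $m$ distinct nonconstant maps $f_j:\Gamma\to\PP^n$ with $f_j^{-1}(D)\subset\Sigma$ satisfy the stronger bound $2g(\Gamma)-2+|\Sigma|\ge(d-2n-m+1)\sum\deg f_j$?
\end{question}

We do not know the best constant in Theorem \ref{euler}(2) for $k\ge2$. This paper also leaves aside two further problems about \eqref{eq:chen}: whether it holds for Zariski general $D$, and whether its coefficient becomes $d-n-1-\varepsilon$, in all genera, outside a proper closed subset.

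\subsection{Conventions}

\begin{enumerate}
\item The ground field is $\BC$. We view $\PP^n$ as the space of lines in $V=\BC^{n+1}$ and write $S_a=\Sym^aV^\vee$. Perverse sheaves are algebraically constructible, with complex coefficients.
\item ``Very general'' means that $D$ has an equation $F\in S_d$ whose coefficients are algebraically independent over $\BQ$. This excludes countably many proper subvarieties of the space of hypersurfaces.
\item For a vector bundle $\mathcal B$ on a curve, $\mumin(\mathcal B)$ is its least Harder--Narasimhan slope. A coherent quotient of rank $r$ has degree at least $r\mumin(\mathcal B)$. Recall that $\mumin$ is additive on tensor products in characteristic zero.
\end{enumerate}

\section{Preliminaries}

\subsection{A deformation lemma}

Write $F=\sum F_\alpha x^\alpha$. Complete the $F_\alpha$ to a transcendence basis of $\BC$ over $\BQ$, and let $\partial_\alpha$ be the derivation $\partial/\partial F_\alpha$ of $\BC$.

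Let $W$ be a smooth projective variety with a simple normal crossing divisor $\Sigma_W$. A local section $G=\sum G_\alpha x^\alpha$ of $S_d\otimes\CO_W$ defines a derivation $\partial_G=\sum G_\alpha\partial_\alpha:\BC\to\CO_W$. Let $\cT_W$ be the $\CO_W$-module of pairs $(\delta,G)$, where $\delta$ is a $\BQ$-derivation of $\CO_W$ that extends $\partial_G$ and preserves the ideal of each component of $\Sigma_W$.

\begin{lem}\label{deform}
\begin{enumerate}
\item There is an exact sequence
\[
0\to T_W(-\log\Sigma_W)\to\cT_W\to S_d\otimes\CO_W\to0.
\]
\item Let $Y$ be a smooth variety defined over $\BQ$ and $u:W\to Y$ a morphism over $\BC$. The differential of $u$ extends to a map $\cT_W\to u^*T_Y$, compatibly with morphisms $Y\to Y'$ defined over $\BQ$.
\item Let $f:W\to\PP^n$ satisfy $f^{-1}(D)\subset\Sigma_W$, and let $x$ be a local lift of $f$ to $V\setminus\{0\}$. The image of $(\delta,G)$ in $f^*T_{\PP^n}$ is the class of $\delta x$ modulo $x$, and
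\begin{equation}\label{eq:log}
G(x)+dF_x(\delta x)=\delta(F(x))\in F(x)\,\CO_W.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Choose local \'etale coordinates adapted to $\Sigma_W$. Each $\partial_G$ has a unique extension that kills them, and the extensions of the zero derivation are the logarithmic vector fields. This gives (1). For (2), apply $\delta$ to pull-backs of functions on $Y$ defined over $\BQ$. In (3), the equality is the chain rule, and the inclusion holds because $F(x)$ is a unit times a monomial in local equations of $\Sigma_W$.
\end{proof}

\subsection{Conjugate maps}\label{conj}

From here to the end of Section \ref{sec:main} we are in the situation of Theorem \ref{main}. Since $\Sigma\ne\emptyset$, the left side of \eqref{eq:main} is at least $-1$. Both assertions of the theorem are therefore clear if $d<2n+2m-2$. We assume $d\ge 2n+2m-2$; in particular $d\ge m$.

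Let $W\to\Gamma$ be the Galois closure of $\pi$, and let $\Sigma_W$ be the reduced preimage of $\Sigma$. Let $\pi_1,\dots,\pi_m:W\to C$ be the morphisms over $\Gamma$, and put
\[
f_j=f\circ\pi_j,\qquad L_j=f_j^*\CO(1).
\]
The $f_j$ are distinct, the Galois group permutes them transitively, and $f_j^{-1}(D)\subset\Sigma_W$. When we speak of their span, or of the conditions they impose on forms, we regard them as points of $\PP^n$ over $\BC(W)$.

\emph{All degrees and slopes on $W$ will be divided by the common degree of the $f_j$.} Thus $\deg L_j=1$, and the torsion sheaf $\cD_j=L_j^d|_{f_j^*D}$ has degree $d$. Let $R$ be the part of the ramification divisor of $W\to\Gamma$ outside $\Sigma_W$. By Riemann--Hurwitz,
\[
\chi:=\frac{m\,(2g(\Gamma)-2+|\Sigma|)}{\deg f}=\deg K_W(\Sigma_W)-\deg R,
\]
and \eqref{eq:main} becomes $\chi\ge m(d-2n-2m+2)$.

Let $\cE$ be the image of $\cT_W\to\bigoplus_j f_j^*T_{\PP^n}$, and let $z=\rk\cE$. The line bundle $T_W(-\Sigma_W)$ injects into $\cE$. The quotient $\cN=\cE/T_W(-\Sigma_W)$ has rank $z-1$, and
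\begin{equation}\label{eq:chi}
\chi=\deg\cN-\deg\cE-\deg R.
\end{equation}

\begin{lem}\label{factor}
There is a surjection $S_d\otimes\CO_W\to\cN$ through which all the evaluation maps $S_d\otimes\CO_W\to\cD_j$ factor.
\end{lem}

\begin{proof}
The surjection comes from Lemma \ref{deform}(1). A local section $G$ of its kernel has a lift $(\delta,G)$ with image zero in $\cE$. If $x$ lifts $f_j$, then $\delta x$ is a multiple of $x$. By Euler's formula and \eqref{eq:log}, $F(x)$ divides $G(x)$.
\end{proof}

Linear dependence among the conjugates makes $\cE$ small.

\begin{lem}\label{blocks}
Suppose that $\{1,\dots,m\}$ is divided into blocks of size $q$, and that the $f_j$ in each block $\beta$ span a subbundle $E_\beta\subset V\otimes\CO_W$ of rank $r$ and degree $-h$. Then
\[
z\le \frac mq\bigl(r(n+1-r)+q(r-1)\bigr).
\]
If moreover $(E_\beta/L_j^{-1})\otimes L_j$ is nef whenever $j\in\beta$, then
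\[
\deg\cE\le m\Bigl(r+\frac{n+1-q}{q}\,h\Bigr).
\]
\end{lem}

\begin{proof}
Let $Y$ parametrize an $(r-1)$-plane $\Lambda_\beta\subset\PP^n$ for each block, together with points $p_j\in\Lambda_\beta$ for $j\in\beta$. It is smooth and defined over $\BQ$, and our data give a morphism $u:W\to Y$. The projection $Y\to(\PP^n)^m$ is an immersion wherever each $\Lambda_\beta$ is spanned by its points. Hence $u^*T_Y$ is a subsheaf of $\bigoplus f_j^*T_{\PP^n}$, and it contains $\cE$ by Lemma \ref{deform}(2). So $z\le\dim Y$, which is the first bound.

The bundle $u^*T_Y$ is built from $m/q$ pull-backs of the tangent bundle of the Grassmannian, each nef of degree $(n+1)h$, and the $m$ bundles $(E_\beta/L_j^{-1})\otimes L_j$, each of degree $r-h$. Under the extra hypothesis it is nef, so $\deg\cE\le\deg u^*T_Y$.
\end{proof}

\subsection{Ramification}

For $j\ne l$ let $\Delta_{jl}$ be the pull-back of the diagonal of $C\times C$ by $(\pi_j,\pi_l)$. Put $\Delta=\sum_{j<l}\Delta_{jl}$.

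\begin{lem}\label{ram}
\begin{enumerate}
\item $R\le\Delta$ as divisors.
\item Suppose that the $f_j$ impose independent conditions on forms of degree $a$, and let $c\ge a$. The cokernel of $S_c\otimes\CO_W\to\bigoplus L_j^c$ has degree at most $am$, and its length at each point is at least the multiplicity of $\Delta$.
\item If $m\le2$, or if the $f_j$ are not collinear, then $\deg\Delta\le m^2/2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $y\in W$ and a local coordinate $t$ at its image in $\Gamma$. Let $\nu_1,\nu_2,\dots$ be the ramification indices of $\pi$ over $t=0$. The index of $W\to\Gamma$ at $y$ is their least common multiple $\nu$. The $i$-th point of the fiber has an analytic coordinate $\tau$ with $\tau^{\nu_i}=t$. Exactly $\nu_i$ of the maps $\pi_j$ send $y$ to this point, and they pull $\tau$ back to the $\nu_i$ different roots of $t$. So the multiplicity of $\Delta$ at $y$ is
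\[
\sum_i\binom{\nu_i}{2}\frac{\nu}{\nu_i}=\frac\nu2\sum_i(\nu_i-1).
\]
This is at least $\nu-1$, because some $\nu_i\ge3$ if $\nu\ge3$.

(2) For $c=a$ the image is globally generated of rank $m$, so the cokernel has degree at most $am$. Multiplying by a linear form that vanishes at none of the $f_j(y)$, we see that the length at $y$ does not increase with $c$. For the lower bound, note that the map factors through the pull-back of $\pi_*f^*\CO(c)$. In the bases $1,\tau,\dots,\tau^{\nu_i-1}$, the inclusion of this pull-back in $\bigoplus L_j^c$ is a block Vandermonde matrix, whose determinant cuts out $\Delta$.

(3) A set of at most $2a+1$ points, no $a+2$ of them collinear, imposes independent conditions on forms of degree $a$. This is \cite[Proposition 1]{EGH} in the plane, and it follows in $\PP^n$ by general projection. Take $a=\lfloor m/2\rfloor$. A line through $a+2$ of the $f_j$ requires $m\ge3$, and shares at least two of the $f_j$ with each of its Galois conjugates. It is therefore invariant and contains all the $f_j$. So there is no such line, and (2) gives $\deg\Delta\le am$.
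\end{proof}

\section{A Special Case of Theorem \ref{main}}

We first treat collinear conjugates, the situation of Remark \ref{sharp}. If $m\ge2$ and the $f_j$ span a subbundle $E$ of rank two and degree $-h$, then $0\le h\le2$, because $L_1^{-1}\oplus L_2^{-1}\subset E\subset V\otimes\CO_W$. The condition on $h$ below is thus automatic for $m\ge3$.

\begin{prop}\label{line}
Suppose that $m\ge2$ and that the $f_j$ span a subbundle $E$ of rank two and degree $-h$, with $h\le 2m/3$. Then
\[
\chi\ge m(d-2n-2m+2)+\frac{3m-5}{2}\,h.
\]
\end{prop}

If $h=0$, then $E$ is constant and $f(C)$ is a line. So the proposition gives both assertions of Theorem \ref{main} in this case.

\begin{proof}
Let $\cK$ and $\mathcal I$ be the kernel and the image of $S_d\otimes\CO_W\to\bigoplus\cD_j$. By Lemma \ref{factor}, $\cN$ is an extension of $\mathcal I$ by a quotient of $\cK$. Hence
\begin{equation}\label{eq:N1}
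\deg\cN\ge\deg\mathcal I+(z-1)\mumin(\cK).
\end{equation}

Apply Lemma \ref{ram} with $a=m-1$. The cokernel of $S_d\otimes\CO_W\to\bigoplus L_j^d$ has degree at most $m(m-1)$, of which at least $\deg R$ lies outside $\Sigma_W$. Its quotient $(\bigoplus\cD_j)/\mathcal I$ is supported on $\Sigma_W$. Therefore
\begin{equation}\label{eq:I}
\deg\mathcal I\ge md-m(m-1)+\deg R.
\end{equation}

To estimate $\mumin(\cK)$, let $p:P\to W$ be the ruled surface of lines in $E$, and let $B\subset P$ be the sum of the $m$ sections $f_j$. Then
\[
\CO_P(B)=\CO_P(m)\otimes p^*A,\qquad A=\bigotimes_j (E/L_j^{-1}),\qquad \deg A=m(1-h).
\]
The bundle $E^\vee$ is globally generated of degree $h$, so its slopes lie in $[0,h]$. Let $\cK_1\subset\cK_2\subset\cK$ be the sheaves of forms vanishing on $P$ and on $B$, respectively. We consider the three graded pieces.

\begin{itemize}
\item $\cK_1$ is a quotient of $E^\perp\otimes S_{d-1}$. Here $E^\perp$ is a subbundle of degree $-h$ of a trivial bundle, so $\mumin(\cK_1)\ge-h$.

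\item $\cK_2/\cK_1=\Sym^{d-m}E^\vee\otimes A^{-1}$ has slopes at least $-m+mh$.

\item $(S_d\otimes\CO_W)/\cK_2=p_*\CO_B(d)$. So multiplication by $F$ embeds $p_*\CO_B$ in $\cK/\cK_2$, and both have rank $m$. Now $p_*\CO_B$ is an extension of
\[
R^1p_*\CO_P(-B)=\bigl(\Sym^{m-2}E^\vee\otimes\det E^\vee\otimes A\bigr)^\vee
\]
by $\CO_W$. Hence $\mumin(\cK/\cK_2)\ge-(m-2)h-h-m(1-h)=-m+h$.
\end{itemize}
Since $h\le2m/3$, it follows that $\mumin(\cK)\ge-(m-h/2)$.

Finally, $(E/L_j^{-1})\otimes L_j$ is a line bundle of degree $2-h\ge0$. Lemma \ref{blocks}, with a single block, gives $z\le 2n-2+m$ and $\deg\cE\le 2m+(n+1-m)h$. Substituting these bounds, \eqref{eq:N1} and \eqref{eq:I} in \eqref{eq:chi}, we get
\[
\chi\ge md-m(m-1)-(2n-3+m)\Bigl(m-\frac h2\Bigr)-2m-(n+1-m)h,
\]
which is the stated inequality.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

We may now assume that the hypotheses of Proposition \ref{line} do not hold. Then $m\le2$ or the $f_j$ are not collinear, and Lemma \ref{ram} gives
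\begin{equation}\label{eq:Delta}
\deg\Delta\le m^2/2.
\end{equation}

\subsection{Flags and blocks}

For $a\ge1$ let $M_{a,j}$ be the kernel of $S_a\otimes\CO_W\to L_j^a$. It is a quotient of $M_{1,j}\otimes S_{a-1}$. The bundle $M_{1,j}$ has rank $n$ and degree $-1$, and it lies in a trivial bundle. Write its Harder--Narasimhan slopes, with multiplicities, as $-w_1,\dots,-w_n$, where
\[
w_1\ge\dots\ge w_n\ge w_{n+1}:=0,\qquad \sum_k w_k=1.
\]
By Galois symmetry they do not depend on $j$. For $1\le k\le n$ put
\[
\theta_k=k(w_k-w_{k+1}),\qquad\text{so that}\qquad \sum_k\theta_k=1,\quad \sum_k\frac{\theta_k}{k}=w_1.
\]
Call $k$ a \emph{break} if $\theta_k>0$. In what follows, sums over $k$ run over the breaks.

For a break $k$, let $\cL_j^k\subset M_{1,j}$ be the Harder--Narasimhan subbundle of rank $n-k$, whose slopes are $-w_{k+1},\dots,-w_n$. Put also $\cL_j^0=M_{1,j}$. The linear forms in $\cL_j^k$ cut out a subbundle $E_j^k\subset V\otimes\CO_W$ which contains $L_j^{-1}$. It has rank $k+1$ and degree $-\eta_k$, where $\eta_k=w_{k+1}+\dots+w_n$.

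\begin{lem}\label{equiv}
If $k$ is a break and $\cL_j^k$ vanishes on $f_l$, then $\cL_j^k=\cL_l^k$.
\end{lem}

\begin{proof}
We have $\cL_j^k\subset M_{1,l}$. All slopes of $\cL_j^k$ are at least $-w_{k+1}$, and all slopes of $M_{1,l}/\cL_l^k$ are at most $-w_k<-w_{k+1}$. So $\cL_j^k\subset\cL_l^k$. Both are subbundles of $S_1\otimes\CO_W$ of the same rank.
\end{proof}

Write $j\sim_k l$ if $\cL_j^k=\cL_l^k$. This equivalence relation is Galois invariant, so its classes have a common size $m_k$ dividing $m$. Put
\[
s=\sum_k\theta_k\,\frac{m_k}{k}.
\]
Note that $0<s\le m$. We shall lose $s$ for each dimension of $\cN$, and the next lemma bounds the total cost.

\begin{lem}\label{balance}
$\displaystyle \deg\cE+zs\le m\sum_k\theta_k\,(2n+1-k+m_k)$.
\end{lem}

\begin{proof}
For a break $k$, let $r_k$ be the rank of the span of a class of $\sim_k$. Then $r_k\le m_k$ and $r_k\le k+1$. Call $k$ \emph{full} if $r_k=k+1$. By Lemma \ref{blocks},
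\[
\frac{z\,m_k}{m}\le r_k(n-k)+r_k(k+1-r_k)+m_k(r_k-1)\le r_k(n-k)+k\,m_k.
\]
Multiplying by $m\theta_k/k$ and summing, we find
\[
zs\le m\sum_k\theta_k(n-k+m_k)+m\epsilon,\qquad\text{where}\quad \epsilon=\sum_{k\ \mathrm{full}}(n-k)\frac{\theta_k}{k}.
\]
It remains to show that $\deg\cE+m\epsilon\le m(n+1)$.

If no break is full, then $\epsilon=0$, and the claim holds because $\bigoplus f_j^*T_{\PP^n}$ is nef of degree $m(n+1)$. Otherwise let $k$ be the smallest full break. Then
\[
\epsilon\le(n-k)w_k\le(n-k)(1-\eta_k).
\]
The class of $j$ spans $E_j^k$, and $E_j^k/L_j^{-1}=(M_{1,j}/\cL_j^k)^\vee$ has the nonnegative slopes $w_1,\dots,w_k$. So the second part of Lemma \ref{blocks} applies. As $m_k\ge k+1$, it gives
\[
\deg\cE\le m\bigl(k+1+(n-k)\eta_k\bigr).
\]
The last two displays prove the claim.
\end{proof}

\subsection{Separating the conjugates}

For $l\ne j$, let $i$ be the largest number, either $0$ or a break, such that $\cL_l^i$ does not vanish on $f_j$. It exists because $f_l\ne f_j$. Put $\cL_{lj}=\cL_l^i$. This bundle of linear forms vanishes on $f_l$ but not on $f_j$. By Lemma \ref{equiv}, the breaks $k>i$ are exactly those with $l\sim_kj$. Hence
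\[
-\mumin(\cL_{lj})=w_{i+1}=\sum_{k:\ l\sim_kj}\frac{\theta_k}{k}=:w(l,j).
\]
The numbers $w(l,j)$ are symmetric in $l$ and $j$, and $\sum_{l\ne j}w(l,j)=s-w_1$. Define
\[
\cP_j=\bigotimes_{l>j}\cL_{lj},\qquad h_j=\sum_{l>j}w(l,j),
\]
with $\cP_m=\CO_W$. Then
\begin{equation}\label{eq:h}
\mumin(\cP_j)=-h_j,\qquad h_j\le s-w_1,\qquad \sum_jh_j=\frac{m(s-w_1)}{2}.
\end{equation}
Finally, let $b_j$ be the degree of the part of $\sum_{l>j}\Delta_{jl}$ outside $\Sigma_W$.

\begin{lem}\label{separate}
$\displaystyle \deg\cN\ge md-\binom m2-\frac{m(s-w_1)}{2}+\sum_j\min(s,b_j)-(z-1)s$.
\end{lem}

\begin{proof}
Multiplication of forms gives maps
\[
\cP_j\otimes S_{d-m+j}\to S_d\otimes\CO_W\to\cN,\qquad 1\le j\le m.
\]
Let $\cN_j$ be the sum of the images of the first $j$ of them, so that $\cN_0=0$ and $\cN_m=\cN$. Fix $j$, and put $a=d-m+j$ and $Q=\cN_j/\cN_{j-1}$. In view of \eqref{eq:h}, it suffices to prove
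\begin{equation}\label{eq:step}
\deg Q\ge a-h_j+\min(s,b_j)-s\rk Q.
\end{equation}

The sheaf $Q$ is a quotient of the middle term of
\[
0\to\cP_j\otimes M_{a,j}\to\cP_j\otimes S_a\to\cP_j\otimes L_j^a\to0.
\]
Let $Q'\subset Q$ be the image of the first term, and let $Q''=Q/Q'$. The first term has slopes at least $-h_j-w_1\ge-s$, so $\deg Q'\ge-s\rk Q'$. It is thus enough to prove \eqref{eq:step} with $Q''$ in place of $Q$.

Suppose that $v=\rk Q''\ge1$. Since $Q''$ is a quotient of $\cP_j\otimes L_j^a$ and $a-h_j\ge-s$, we have
\[
\deg Q''\ge v(a-h_j)\ge a-h_j+s-vs,
\]
as required.

Suppose that $Q''$ is torsion. The map $\cN\to\cD_j$ of Lemma \ref{factor} kills $\cN_{j-1}$, since $\cP_i$ vanishes on $f_j$ for $i<j$. The induced map on $Q$ kills $Q'$. So $Q''$ surjects onto the image of
\[
\cP_j\otimes L_j^a\to L_j^d\to\cD_j.
\]
The first arrow is nonzero by the choice of the $\cL_{lj}$. Its image is $L_j^d(-Z)$ for an effective divisor $Z$, and being a quotient of $\cP_j\otimes L_j^a$, it has degree $d-\deg Z\ge a-h_j$. The evaluation $\cL_{lj}\to L_j$ vanishes on the subscheme $\Delta_{jl}$, where $f_j$ and $f_l$ agree. Hence $Z\ge\sum_{l>j}\Delta_{jl}$, and the part of $Z$ on $\Sigma_W$ has degree at most $\deg Z-b_j$. As $\cD_j$ is supported on $\Sigma_W$, we conclude that
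\[
\deg Q''\ge d-\deg Z+b_j\ge a-h_j+b_j.\qedhere
\]
\end{proof}

\subsection{End of the proof}

By Galois symmetry, $\sum_{l\ne j}\deg\Delta_{jl}=2\deg\Delta/m$ for every $j$. Together with \eqref{eq:Delta} and Lemma \ref{ram}(1), this gives
\[
b_j\le m,\qquad \deg R\le\sum_jb_j\le\frac{m^2}{2}.
\]
Since $s$ and $b_j$ both lie in $[0,m]$, we have $\min(s,b_j)\ge sb_j/m$. Therefore
\begin{equation}\label{eq:R}
\deg R-\sum_j\min(s,b_j)\le\Bigl(1-\frac sm\Bigr)\sum_jb_j\le\frac{m(m-s)}{2}.
\end{equation}
Substituting Lemma \ref{separate} and \eqref{eq:R} in \eqref{eq:chi}, we obtain
\[
\frac{\chi}{m}\ge d-m+\frac12+\frac{w_1}{2}+\frac sm-\frac{\deg\cE+zs}{m}.
\]
By Lemma \ref{balance} it follows that
\[
\frac\chi m\ge (d-2n-2m+2)+\sum_k\theta_kc_k,
\qquad
c_k=m-m_k+k-\frac52+\frac1{2k}+\frac{m_k}{km}.
\]

The number $c_k$ is a nonincreasing function of $m_k$. For $k\ge2$ we use $m_k\le m$ and get
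\[
c_k\ge k-\frac52+\frac{3}{2k}\ge\frac14.
\]
Suppose that $1$ is a break and $m\ge2$. If $m_1=m$, then the $f_j$ span $E_1^1$, which has rank two and degree $-\eta_1\ge-1$. Proposition \ref{line} would then apply, contrary to our assumption. So $m_1\le m/2$ and $c_1\ge(m-1)/2$. This proves \eqref{eq:main}, with strict inequality, for $m\ge2$.

If $m=1$, then $c_1=0$, and \eqref{eq:main} holds again. Equality forces $\theta_1=1$, hence $\eta_1=0$. Then $E_1^1$ is constant and $f(C)$ is a line. Theorem \ref{main} is proved. \qed

\section{Proofs of Theorems \ref{euler} and \ref{xu}}

\subsection{The logarithmic tangent bundle of the universal family}

As $D$ is smooth, $dF:V\otimes\CO(1)\to\CO(d)$ is surjective with kernel $T_{\PP^n}(-\log D)$. Define a vector bundle on $\PP^n$ by
\[
\cF=\ker\bigl((V\otimes\CO(1))\oplus(S_d\otimes\CO)\to\CO(d)\bigr),\qquad (v,G)\mapsto dF(v)+G.
\]
It is an extension of $S_d\otimes\CO$ by $T_{\PP^n}(-\log D)$. So it has rank $n+N$, where $N=\dim S_d$, and determinant $\CO(n+1-d)$. The following fact is due to Pacienza and Rousseau \cite{PR}; we recall the short proof.

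\begin{lem}\label{gg}
$\cF(1)$ is globally generated.
\end{lem}

\begin{proof}
The projection $\cF\to V\otimes\CO(1)$ is surjective, and each global section $v$ of the target lifts to $(v,-dF(v))$. Its kernel is the bundle of forms of degree $d$ vanishing at the given point. This is a quotient of $\Omega_{\PP^n}(1)\otimes S_{d-1}$, and $\Omega_{\PP^n}(2)$ is globally generated.
\end{proof}

Let $f:W\to\PP^n$ be as in Lemma \ref{deform}(3). By \eqref{eq:log}, the formula
\begin{equation}\label{eq:phi}
\phi(\delta,G)=\Bigl(\delta x-\frac1d\,\frac{\delta(F(x))}{F(x)}\,x,\ G\Bigr)
\end{equation}
defines a map $\phi:\cT_W\to f^*\cF$, independent of the lift $x$. It induces the identity on $S_d\otimes\CO_W$ and restricts to the logarithmic differential
\[
df:T_W(-\log\Sigma_W)\to f^*T_{\PP^n}(-\log D).
\]
So $\phi$ and $df$ have the same cokernel. By Lemma \ref{gg},
\begin{equation}\label{eq:coker}
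\operatorname{coker}(df)\otimes f^*\CO(1)\ \text{ is globally generated.}
\end{equation}

\subsection{Proof of Theorem \ref{euler}}

For an irreducible subvariety $Z\not\subset D$, let $\Lambda_Z$ be the closure, in the total space of $\Omega_{\PP^n}(\log D)$, of the conormal bundle of the smooth locus of $Z\setminus D$. Let $I(Z)$ be the intersection number of $\Lambda_Z$ with the zero section.

The characteristic cycle of a perverse sheaf $\cP$ on $U$ is a sum of conormal varieties with multiplicities $n_Z\ge0$. The logarithmic index theorem of Wu and Zhou \cite{WZ} states that
\[
\chi(U,\cP)=\sum_Z n_Z\,I(Z).
\]
The intersection complex of $Z\setminus D$ has $n_Z=1$ and Euler characteristic $(-1)^{\dim Z}\chi_{IH}(Z\setminus D)$. Also $I(Z)=1$ if $Z$ is a point. Both parts of the theorem therefore follow from
\begin{equation}\label{eq:index}
I(Z)\ge(d-2n+k-1)\,d^{k-1}\deg Z\qquad (k=\dim Z\ge1).
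\end{equation}

Let $H$ be the hyperplane class, so that $c(\Omega_{\PP^n}(\log D))=(1-H)^{n+1}/(1-dH)$. For $0\le i\le n$ let $\gamma_i$ be the coefficient of $H^i$ in
\[
\frac{(1-H)^{n+1}}{(1-dH)(1+H)^{n-i}}.
\]
Then $\gamma_0=1$ and $\gamma_i=\sum_{r=0}^i(-1)^ra_rd^{i-r}$, where $a_r$ counts the monomials of degree $r$ in $2n+1-i$ variables that are squarefree in the first $n+1$ variables. For $i\ge1$ we have $a_{r+1}\le(2n+1-i)a_r\le da_r$. The terms of the alternating sum are thus nonincreasing in absolute value, and
\begin{equation}\label{eq:gamma}
\gamma_i\ge d^i-a_1d^{i-1}=(d-2n+i-1)\,d^{i-1}\ge0.
\end{equation}
Since $I(\PP^n)=\gamma_n$, this settles the case $k=n$.

Let $k<n$. Choose a resolution $W$ of the $(n-1)$-dimensional variety of lines in the cone $\Lambda_Z$, with projection $f:W\to\PP^n$, such that $\Sigma_W=f^{-1}(D)$ has simple normal crossings. There is a tautological line bundle quotient $f^*T_{\PP^n}(-\log D)\to\xi$. It kills the image of $df$, because that image is generically tangent to $Z$. By \eqref{eq:coker}, the class $\zeta=c_1(\xi)+H$ is nef on $W$.

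The intersection of a cone with the zero section is given by its Segre class \cite[Examples 4.1.2 and 4.1.8]{Fu}. Hence
\[
I(Z)=\int_W\frac{c(\Omega_{\PP^n}(\log D))}{1-c_1(\xi)}
=\int_W\frac{(1-H)^{n+1}}{(1-dH)(1+H-\zeta)}
=\sum_{i=0}^{n-1}\gamma_i\int_WH^i\zeta^{\,n-1-i}.
\]
Every term is nonnegative. The integral with $i=k$ equals $\deg Z$, since the conormal directions at a general point of $Z$ form a linear space $\PP^{n-1-k}$ with hyperplane class $\zeta$. So $I(Z)\ge\gamma_k\deg Z$, and \eqref{eq:gamma} gives \eqref{eq:index}. \qed

\subsection{Proof of Theorem \ref{xu}}

We may assume that $C\not\subset D$ and $d\ge2n$. Let $f:W\to\PP^n$ be the normalization of $C$, and let $\Sigma_W=f^{-1}(D)$. A basis $G_1,\dots,G_N$ of $S_d$ identifies $\det\cT_W^\vee$ with $K_W(\Sigma_W)$. Therefore $\phi$ pulls back each global section $\alpha$ of
\begin{equation}\label{eq:forms}
\textstyle\bigwedge^{N+1}\cF^\vee\ \cong\ \bigwedge^{n-1}(\cF(1))\otimes\CO(d-2n)
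\end{equation}
to a one-form $\phi^*\alpha$ on $W$ with at most simple poles, all on $\Sigma_W$.

We compute its residue at a point $y\in\Sigma_W$ over $p\in C\cap D$. Let $\mu_y$ be the multiplicity of $f^*D$ at $y$, let $t$ be a local coordinate there, and let $\delta_i$ be the extension of $\partial_{G_i}$ that kills $t$. The residue is the value of $\alpha$ on the image of
\[
(t\partial_t,0)\wedge(\delta_1,G_1)\wedge\dots\wedge(\delta_N,G_N).
\]
Fix a vector $\hat p\in V$ over $p$, and choose the lift $x$ with $x(y)=\hat p$. Since $\delta_i$ preserves the maximal ideal of $y$, we have $(\delta_ix)(y)=\partial_{G_i}\hat p$. By \eqref{eq:phi}, at the point $y$,
\[
\phi(t\partial_t,0)=-\frac{\mu_y}{d}\,(\hat p,0),\qquad
\phi(\delta_i,G_i)\equiv(\partial_{G_i}\hat p,\,G_i)\pmod{(\hat p,0)}.
\]
The image of the wedge product is thus $\mu_y\,\omega_p$, where $\omega_p\in\bigwedge^{N+1}\cF|_p$ is nonzero and does not depend on the branch $y$. The residue theorem gives
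\begin{equation}\label{eq:res}
\sum_{p\in C\cap D}(C\cdot D)_p\ \alpha(\omega_p)=0.
\end{equation}

Suppose that $|C\cap D|\le d-2n+1$, and fix $p\in C\cap D$. Some form of degree $d-2n$ vanishes at all the other points of $C\cap D$ but not at $p$. By Lemma \ref{gg} and \eqref{eq:forms}, its product with a suitable section of $\bigwedge^{n-1}(\cF(1))$ is a section $\alpha$ with $\alpha(\omega_p)\ne0$. Then \eqref{eq:res} has exactly one nonzero term, a contradiction. \qed

\end{document}
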